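# Almost global nonlinear stability of hard stars

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider static stars in Christodoulou's hard phase model, a free boundary problem for the Einstein–Euler equations. We treat every strictly linearly stable star whose central density lies outside a set of Hausdorff dimension zero. For every $d$, sufficiently smooth spherically symmetric perturbations of size $\varepsilon$ exist and remain of size $O(\varepsilon)$ for time $\varepsilon^{-d}$. For these stars, this proves the orbital stability conjecture of Fournodavlos and Schlue on all polynomial time scales, with a loss of derivatives. The star need not be small.

## 1. Introduction

### 1.1 Previous results

A hard star is a ball of perfect fluid with equation of state $p=\rho-\rho_0$, surrounded by vacuum. Local well-posedness is due to Christodoulou [Ch] in spherical symmetry and to Miao and Shahshahani [MS] in general. The following is known about stability.

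* Fournodavlos and Schlue [FS] constructed small static stars. They proved positivity of the second variation of the mass, boundedness for the linearised equations, and a bound on the linearised mass aspect. They also found periodic linear oscillations. Their Conjecture 1.1 asserts nonlinear orbital stability of small stars.
* Hao and Miao [HM] constructed the stars for all central densities. They proved that there is no growing mode at small central density, and proved linear and nonlinear instability at large central density.
* Hao and Xu [HX] proved a turning point principle for relativistic liquid stars, following Hadžić and Lin [HL] for gaseous stars. In particular, the linearised operator has a kernel exactly at the critical points of the total mass along the static family [HX, Theorem 1.2(i)].

All the dynamical stability statements in this list concern the linearised equations. To my knowledge, no long-time nonlinear stability theorem was known for any hard star. The problem is quasilinear, and there is no decay, because in spherical symmetry no energy leaves the star.

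### 1.2 Setting

Choose units with $4\pi\rho_0=1$, and measure $\rho,p$ in units of $\rho_0$. In terms of the particle density $n$, we have $\rho=(n^2+1)/2$ and $p=(n^2-1)/2$. Write the metric as
$$A^{-1}(-c^2dt^2+dr^2)+r^2g_{S^2},\qquad A=1-2m/r .$$
For the velocity potential $\phi$ put $\Pi=\phi_t/c$ and $P=-\phi_r$. Then
$$\sqrt A\,\Pi=n\cosh\beta,\qquad \sqrt A\,P=n\sinh\beta,$$
where $\beta$ is the rapidity of the fluid. With $g=m/r^2$, the equations inside the star are
$$m_r=\tfrac12r^2\big(1+A(\Pi^2+P^2)\big),\qquad (\log c)_r=(2g-r)/A, \tag{1}$$
$$P_t+(c\Pi)_r=0,\qquad (r^2\Pi)_t+(r^2cP)_r=0. \tag{2}$$
At the centre $m=0$. The surface moves with the fluid velocity $cP/\Pi$, and on it $n=1$ and $c=A$. The exterior is Schwarzschild, and $t$ is Schwarzschild time.

These equations imply
$$(\log(c/A))_r=r(\Pi^2+P^2),\qquad m_t=-r^2cA\Pi P. \tag{3}$$
For the second identity, note that $e=m_t+r^2cA\Pi P$ solves $e_r=-r(\Pi^2+P^2)e$ with $e(0)=0$. The remaining Einstein equation follows from the Bianchi identity.

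Each central density $\rho_c>1$ gives a static star, with radius $R$ and mass $M$ [HM]. We mark its profiles by $*$. They solve the Tolman–Oppenheimer–Volkoff (TOV) system
$$m_r=r^2\rho,\qquad (\log n)_r=-(g+rp)/A,$$
and they are analytic in $(r,\rho_c)$.

Let $\lambda_1<\lambda_2<\cdots$ be the eigenvalues of the radial pulsation problem (11) below, and set
$$\mathcal S=\{\rho_c>1:\lambda_1>0\}.$$
This open set contains $(1,\rho_\dagger)$, where $\rho_\dagger$ is the first critical point of $M(\rho_c)$; see §2.5. When $\lambda_1<0$ there is a growing mode.

Suppose a perturbed star has $1+\nu$ times as many particles as the static one. We label its shells by $y\in[0,R]$ through
$$r^2\Pi\,dr=d\chi:=(1+\nu)y^2\Pi_*(y)\,dy. \tag{4}$$
Extend $q=\log(n/n_*(y))$ evenly and $\beta$ oddly to $[-R,R]$. Our unknown is the single function
$$u=q+\beta .$$

Write $f=f_e+f_o$ for the splitting into even and odd parts. Let $\mathcal H^j$ be the space of $f$ for which the scalar $f_e(|x|)$ and the vector field $f_o(|x|)x/|x|$ belong to $H^j$ of the ball $B_R\subset\mathbb R^3$. Denote its norm by $\|\cdot\|_j$, and put
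$$|||u|||_k=\sum_{i\le k}\|\partial_t^iu\|_{k-i},\qquad \mathcal D=\{f\in\mathcal H^1:f_e(R)=0\}.$$
The vanishing pressure condition is $u\in\mathcal D$.

The pair $(u,\nu)$ determines all other quantities (Lemma 1). Data $(u^0,\nu)$ are *compatible to order $k$* if the formal time derivatives of orders $0,\dots,k-1$, computed from the equations, lie in $\mathcal D$. These are the usual conditions, necessary for a solution with $|||u|||_k<\infty$.

### 1.3 The result

**Theorem.** *There is a set $\mathcal E\subset\mathcal S$ of Hausdorff dimension zero with the following property. Let $\rho_c\in\mathcal S\setminus\mathcal E$, and let $d\ge1$, $k\ge6$ be integers. Then there are $k_0,C,\varepsilon_0>0$ such that all data compatible to order $k_0$ with*
$$\|u^0\|_{k_0}+|\nu|\le\varepsilon\le\varepsilon_0$$
*give a unique solution of the nonlinear free boundary problem for $|t|\le\varepsilon^{-d}$. On this time interval:*

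1. $|||u(t)|||_k\le C\varepsilon$.
2. *The pressure is positive in the interior, there are no trapped spheres, and*
$$|r/y-1|\le C\varepsilon,\qquad |m/r-m_*(y)/y|\le C\varepsilon y^2 .$$
3. *The solution stays within $C\varepsilon^{d}$, in $\mathcal H^k$, of a quasi-periodic function of $t$.*

These are nonlinear versions of the boundedness, mass aspect and oscillation results of [FS], and they are not restricted to small stars. The theorem does not settle the conjecture for infinite time. It also makes no claim for $\rho_c\in\mathcal E$.

### 1.4 Method

In §3 we prove a Diophantine condition for the pulsation frequencies together with the light-crossing frequency. The frequencies are not explicit. We obtain their nondegeneracy by analytic continuation into the *unstable* regime $\rho_c\to\infty$.

In §4 we construct approximate solutions of arbitrary accuracy. In §5 we bound the linearised flow around them by a power of $\varepsilon^{-1}$ that does not depend on the accuracy. In §6 an energy weighted along reflected light rays closes the quasilinear estimate.

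Several ideas come from elsewhere. Long-time stability through approximate solutions and normal forms goes back to Bourgain [Bo] and Bambusi–Grébert [BG]. The use of reversibility follows Berti–Delort [BD]. The transversality argument is modelled on degenerate KAM theory [BBM]. The high-density limit was used to prove instability in [HLR, HM]. Section 5 is a quantitative form of the classical adiabatic invariance of wave action.

## 2. Structure of the equations

### 2.1 Notation

Put
$$\sigma f(y)=f(-y),\qquad \langle f,f'\rangle=\int_{-R}^Rff'y^2dy,$$
$$Df=f_y+\frac{f-\sigma f}{y},\qquad \mathsf Mf(y)=\int_0^1\theta^2f(\theta y)\,d\theta .$$
The operator $D$ is the gradient on even parts and the divergence on odd parts. The operator $\mathsf M$ is bounded on every $\mathcal H^j$, and $f_o/y=\mathsf MDf_o$.

By elliptic regularity for the Dirichlet Laplacian, $D:\mathcal D\cap\mathcal H^{j+1}\to\mathcal H^j$ is an isomorphism. Its inverse is $f\mapsto y\mathsf Mf_e-\int_y^Rf_o$. Moreover $D$ is skew-adjoint on $\mathcal D$, and
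$$D\sigma=-\sigma D,\qquad [D,f]=f_y+\frac{f-\sigma f}{y}\,\sigma. \tag{5}$$

Multiplication maps $\mathcal H^i\times\mathcal H^j$ to $\mathcal H^l$ when $l\le\min(i,j)$ and $i+j-l\ge2$. Hence, for $k\ge2$, the time jets $(f,f_t,\dots,\partial_t^kf)$ form a Banach algebra $\mathcal J^k$ with norm $|||\cdot|||_k$.

### 2.2 The evolution equation

Regard $z=(r,P)$ as a pair of odd functions of $y$. Then (4) determines $\Pi$, and (1) determines $m$ and $c$. With time derivatives now taken at fixed $y$, the system (2) becomes $z_t=X(z)$, where
$$X_r=cP/\Pi,\qquad X_P=-(c\Pi)_r+(cP/\Pi)P_r .$$

In the coordinates $(t,r)$, equations (1)–(3) give
$$(\partial_t+c\partial_r)\log(\Pi+P)=-c_r-c(1-e^{-2\beta})/r,$$
$$(\partial_t+c\partial_r)\log A=c_r-cr(\Pi-P)^2 .$$
Since $u+\log n_*=\log(\sqrt A(\Pi+P))$, we obtain on $[-R,R]$
$$u_t=\mathcal X(u):=-s\,(u+\log n_*)_y-\frac{c(1-e^{-2\beta})}{r}-\frac cA\Big(g+\frac r2(n^2e^{-2\beta}-1)\Big), \tag{6}$$
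where $s=c(1-\tanh\beta)/r_y$. We usually suppress the dependence on $\nu$.

Write $z=Z(u)$. The computation above takes place at a fixed time, so it proves the identity
$$X(Z(u))=Z'(u)\mathcal X(u). \tag{7}$$
Thus (6), with $u\in\mathcal D$, is equivalent to the free boundary problem. The equation is reversible:
$$\mathcal X(\sigma u)=-\sigma\mathcal X(u),\qquad s(\sigma u)=\sigma s(u).$$

**Lemma 1.** *Let $k\ge2$. The functions $\varrho=r/y$, $\mu=m/y^3$, $r_y$, $c$ and $s$ depend analytically on small $(u,\nu)$, both in $\mathcal H^k$ and in $\mathcal J^k$. The map $\mathcal X$ is analytic from $\mathcal H^{k+1}$ to $\mathcal H^k$.*

*For $k\ge4$, write $\mathcal X(u)=-sDu+F(u)$. Then $F$ is analytic from $\mathcal J^k$ to the space with norm $|||F|||_{k-1}+\|\partial_t^kF\|_0$, and*
$$|||F|||_{k-1}\lesssim|||u|||_{k-1}+|\nu|+|||u|||_k^2 .$$

*Proof.* Put
$$\kappa=\frac{(1+\nu)\Pi_*\sqrt A}{n\cosh\beta},\qquad E=\tfrac12(1+n^2\cosh2\beta).$$
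The constraints read
$$\varrho^3=3\mathsf M\kappa,\qquad \mu=\mathsf M(\kappa E),\qquad A=1-2y^2\mu/\varrho .$$
Linearise in $(\varrho,\mu)$ at the static star. The result is an invertible multiplication operator plus terms of the form $\mathsf M(y^2\,\cdot)$, which gain one derivative. It is injective by Gronwall's inequality, hence invertible on every $\mathcal H^j$. The implicit function theorem gives $\varrho$ and $\mu$.

Next $r_y=\kappa/\varrho^2$, and $c$ is obtained by integrating (1) inward from $c(R)=A(R)$. No derivative is lost in this boundary value, because $\varrho^3(R)$ and $\mu(R)$ are integrals over the ball.

By (6), $F=F_1+(\beta/y)F_2$, where $F_1,F_2$ are analytic in the algebra and
$$F_2=2s-\frac{c(1-e^{-2\beta})}{\beta\varrho}.$$
Both $F_1$ and $F_2$ vanish identically when $(u,\nu)=0$. Also $F_2$ always vanishes at $y=0$, where $r_y=\varrho$. The product rules handle every term except $(\partial_t^k\beta)F_2/y$. For this term use $\|F_2/y\|_{L^\infty}\lesssim\|F_2\|_3$. ∎

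**Lemma 2.** *Let $k\ge6$. Data that are small in $\mathcal H^k\times\mathbb R$ and compatible to order $k$ give a unique solution in $\bigcap_{i\le k}C^i([0,T_0];\mathcal H^{k-i})$, with $T_0>0$ uniform. The solution continues as long as it remains small in this space.*

*Proof.* This is the standard iteration. Given $\tilde u$ with the prescribed initial jet, solve
$$u_t+s(\tilde u)Du=F(\tilde u),\qquad u\in\mathcal D.$$
The operators $sD$ have the fixed domain $\mathcal D$ and are skew-adjoint for $\langle s^{-1}\cdot,\cdot\rangle$. The linear theory of [K] applies, and compatibility allows $k$ differentiations in time.

Let $\delta$ be the size of the data, and suppose $|||\tilde u|||_k\le C_1\delta$. The energy identity and Lemma 1 bound $\sum_{i\le k}\|\partial_t^iu\|_0$ by $C\delta(1+T_0C_1)$. Integration in time gives the same bound for $|||\tilde u|||_{k-1}$. Solving the equation for $Du$ then gives
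$$|||u|||_k\le C\delta(1+T_0C_1+C_1^2\delta).$$
So the iteration preserves a ball when $C_1$ is large and $T_0,\delta$ are small.

On this ball $s$ and $F$ are Lipschitz in $\mathcal H^0$, by the top jet component of Lemma 1. Hence the iteration contracts in $C([0,T_0];\mathcal H^0)$. The linear theory gives continuity of the top derivatives of the limit. Its later values are again compatible, so the construction can be repeated. ∎

### 2.3 Linearisation

A *smooth coefficient* is a function of $y$, depending on $(u,\nu)$, that for each $j$ is analytic from a neighbourhood of zero in some $\mathcal H^{j'}\times\mathbb R$ to $C^j[-R,R]$. If a smooth coefficient always vanishes at $y=0$, its quotient by $y$ is also a smooth coefficient.

**Lemma 3.** *We have*
$$\mathcal X'(u)w=-sDw-bw-\tilde b\,\sigma w-\mathcal Kw,$$
*where $b,\tilde b$ are smooth coefficients and $b(\sigma u)=-\sigma b(u)$. The operator $\mathcal K$ is bounded on each $\mathcal H^j$ and analytic in sufficiently regular $(u,\nu)$. It satisfies*
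$$\|\mathcal K(sDw)\|_0\lesssim\|w\|_0^{1/2}\|w\|_1^{1/2}. \tag{8}$$
*Also, $Z'(u):\mathcal H^0\to\mathcal H^1_{\rm odd}\times\mathcal H^0_{\rm odd}$ is an isomorphism, analytic in the same sense.*

*Proof.* Let $\delta$ denote variation in the direction $w$. Write $\equiv$ for equality modulo smooth coefficients times $w,\sigma w,\delta r,\delta g$.

From $r_y=\kappa y^2/r^2$ we get $\delta r_y\equiv-2r_y\delta r/r$, and so $D\delta r\equiv0$. From $g_y=r_y(E-2g/r)$ we get
$$D\delta g\equiv\frac{2r_y}{r}\Big(\frac{3g}r-E\Big)\delta r\equiv0,$$
because $3g/r=E$ at the centre. Thus $\mathbf y=(\delta r,\delta g)$ solves
$$(D+B_0)\mathbf y=B_1w+B_2\sigma w$$
with smooth coefficients. After applying $D^{-1}=y\mathsf M$, this is a Volterra equation. Hence $D+B_0:\mathcal H^{j+1}_{\rm odd}\to\mathcal H^j_{\rm even}$ is invertible.

This proves that $Z'$ is bounded. Its inverse is obtained by recovering $\delta\Pi$ from (4), then $\delta m$ from (1), and then $w$.

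Now vary (6). Modulo the same terms and a smooth multiple of $\delta c$,
$$\delta\mathcal X\equiv-sDw+\frac{2\delta\beta}{y}\Big[s-\frac{ce^{-2\beta}}\varrho\Big]+\frac{\delta r}{r}\Big[\frac{c(1-e^{-2\beta})}r-2s(u+\log n_*)_y\Big].$$
Both brackets vanish at $y=0$. This gives the decomposition, with $\mathcal Kw$ a smooth combination of $\delta r,\delta g,\delta c$.

Vary the equation $(\log c)_y=r_y(2g-r)/A$, and integrate the term containing $\delta r_y$ by parts. This gives $\|\delta c\|_0\lesssim\|\mathbf y\|_0+|\mathbf y(R)|$.

To prove (8), replace $w$ by $sDw$. By (5), the source in the equation for $\mathbf y$ has the form $Df_1+f_0$. Here $f_0,f_1$ are smooth combinations of $w,\sigma w$, and $f_1$ is odd. Therefore $\|\mathbf y-f_1\|_1\lesssim\|w\|_0$, and
$$\|\mathcal K(sDw)\|_0\lesssim\|w\|_0+|w(R)|+|w(-R)|.$$
The trace inequality gives (8).

Finally, average the decomposition with the one given by $\mathcal X'(u)=-\sigma\mathcal X'(\sigma u)\sigma$. This gives the symmetry of $b$ and preserves the other properties. ∎

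### 2.4 The mass as a Hamiltonian

Fix $\nu$. Let $H(z)$ be the total mass, and set
$$\Omega(z_1,z_2)=\int_0^R(r_1P_2-P_1r_2)\,d\chi .$$
Denote variations at fixed $r$ by $\delta_E$. By (1), (3) and (4),
$$\big(\tfrac cA\delta_Em\big)_r=cr^2(\Pi\delta_E\Pi+P\delta_EP),\qquad r^2\delta_E\Pi=-(r^2\Pi\delta r)_r,$$
and $\delta_EP=\delta P-P_r\delta r$. Integration by parts yields
$$H'(z)\delta z=\Omega(X(z),\delta z)-(r^2p\,\delta r)|_{y=R}.$$
Differentiate once more, at $z=Z(u)$ with $u\in\mathcal D$, in a direction $z_1\in Z'(u)\mathcal D$. The surface pressure and its variation both vanish, so
$$H''(z)(z_1,z_2)=\Omega(X'(z)z_1,z_2). \tag{9}$$

The form $H''(z)$ is bounded on $\mathcal H^1_{\rm odd}\times\mathcal H^0_{\rm odd}$, and analytic in sufficiently regular $(u,\nu)$. Indeed, (1) has the form $m_y=y^2\mathcal G(y,\varrho,r_y,P,\mu)$ with $\mathcal G$ analytic. Using the integrating factor $c/A$,
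$$H''(\delta z,\delta z)=\int_0^R\frac cA\,\mathcal G''[\delta\varrho,\delta r_y,\delta P,\delta\mu]\,y^2dy .$$
The $\mathcal H^0$ norms of all four variations are bounded by $C(\|\delta r\|_1+\|\delta P\|_0)$.

### 2.5 The static operator

In this subsection and in §3, all coefficients are static. The product $\varpi=c\Pi$ is constant. Put
$$x=\int_0^r\Pi\,dr,\quad L=x(R),\quad \mathsf U=\frac{2(1-r^2)}A,\quad \mathsf b=\frac{R-M/R^2}{\sqrt{A(R)}},\quad \Xi=r^2\Pi\,\delta r .$$
The variations at fixed $r$ are
$$\delta_E\log\Pi=-\Xi_x/r^2,\qquad \delta_Em=-A\Pi\Xi,\qquad (\delta_E\log c)_x=-\mathsf U\Xi/r^2.$$
Hence the linearisation of (2) is
$$\varpi^{-2}\Xi_{tt}=r^2(r^{-2}\Xi_x)_x+\mathsf U\Xi. \tag{10}$$
Linearising $n=1$ on the moving surface gives $\Xi_x=\mathsf b\Xi$. We arrive at Chandrasekhar's pulsation problem, for $\Xi$ regular at the centre:
$$-r^2(r^{-2}\Xi_x)_x-\mathsf U\Xi=\lambda\Xi,\qquad \Xi_x(L)=\mathsf b\,\Xi(L). \tag{11}$$
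In the unknown $\delta r/r$, this is the problem studied in [HM, HX].

It is a Sturm–Liouville problem in $L^2(r^{-2}dx)$. Its eigenvalues are simple, and therefore analytic in $\rho_c\in(1,\infty)$. Its quadratic form is
$$\mathfrak a[\Xi]=\int_0^L(\Xi_x^2-\mathsf U\Xi^2)r^{-2}dx-\mathsf bR^{-2}\Xi(L)^2 .$$
As $\rho_c\downarrow1$ we have $R\to0$. The inequality $\Xi(x)^2\le\int_0^xr^2\cdot\int_0^L\Xi_x^2r^{-2}$ shows that the last two terms are then $O(R^2)$ times the first. So $\lambda_1>0$ for small stars. The kernel criterion of [HX] now gives $(1,\rho_\dagger)\subset\mathcal S$.

Let $\rho_c\in\mathcal S$ and $\mathcal A=\mathcal X'(0)$. Let $\mathcal Q$ be the pullback of $H''$ by $Z'(0)$. By (9),
$$\mathcal Q(w,w)=\int_0^Rcr^2(\delta P)^2dr+\varpi\,\mathfrak a[\Xi]\simeq\|w\|_0^2 .$$
The operator $\mathcal A$, with domain $\mathcal D$, is skew-adjoint for $\mathcal Q$. It has an orthonormal basis of smooth eigenfunctions $e_j$, $j\in\mathbb Z\setminus\{0\}$, with
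$$\mathcal Ae_j=i\omega_je_j,\qquad \omega_{\pm j}=\pm\varpi\sqrt{\lambda_j}\ \ (j\ge1),\qquad e_{-j}=\overline{e_j}=\sigma e_j .$$
Put $\omega_0=0$ and $\hat\omega_j=L\omega_j/(\pi\varpi)$. Note that $L/\varpi=\int_0^Rdr/c$ is the light-crossing time from the centre to the surface.

## 3. Nonresonance

A multi-index is a finitely supported map $\alpha:\mathbb Z\to\mathbb N_0$. Write
$$|\alpha|=\sum_j\alpha_j,\qquad \langle\alpha\rangle=\prod_j(1+|j|)^{\alpha_j},$$
and let $1_j$ be the unit multi-index at $j$. Call $\alpha$ *paired* if $\alpha_j=\alpha_{-j}$ for all $j$.

**Proposition 4.** *There is a set $\mathcal E\subset\mathcal S$ of Hausdorff dimension zero such that, for $\rho_c\in\mathcal S\setminus\mathcal E$ and every $N$, there is $l$ with*
$$\operatorname{dist}(\hat\omega\cdot\alpha,\mathbb Z)\gtrsim\langle\alpha\rangle^{-l}\qquad\text{for all unpaired $\alpha$ with $|\alpha|\le N$.} \tag{12}$$

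### 3.1 The limit $\rho_c\to\infty$

Put $Q=1/A$ and $\mathsf w=r\Pi$. The static equations become
$$r_x=\frac r{\mathsf w},\qquad \mathsf w_x=2-(1-r^2)Q,\qquad Q_x=\frac Q{\mathsf w}\big(1+\mathsf w^2-(1-r^2)Q\big). \tag{13}$$

Let $n_c=n(0)$. Fix a small constant $\theta_0>0$, and call $r\le\theta_0/n_c$ the *core*. The rest of the star is the *outer region*.

In the variables $n_cr$, $n_cm$, $n/n_c$, the TOV system depends regularly on $n_c^{-2}$, including at $n_c^{-2}=0$. This rescaling leaves $x,Q,\mathsf w$ unchanged. So the core has bounded $x$-length, and the rescaled profiles converge smoothly on it.

**Lemma 5.** *As $\rho_c\to\infty$, we have $L\to\infty$ and $R\gtrsim1$. In the outer region, $(r,\mathsf w,Q)$ stays in a fixed compact subset of $[0,\infty)\times(0,\infty)^2$, and*
$$\frac1L\int_{\rm outer}\big(r+|\mathsf w-1|+|Q-2|\big)\,dx\to0 .$$

*Proof.* Buchdahl's inequality [Bu] states that $2m/r\le8/9$ in a static fluid ball with nonincreasing density and nonnegative pressure. Hence $1\le Q\le9$ and $r^2\rho\le3m/r\le4/3$. It follows that $r\le2$ and $\mathsf w^2=r^2n^2Q\le24$.

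For $\mathcal V=\tfrac12\mathsf w^2-\log\mathsf w+Q-2\log Q$, the system (13) gives
$$r\frac{d\mathcal V}{dr}=-(Q-2)^2+r^2Q(\mathsf w^2+Q-3).$$
The last term has bounded integral against $dr/r$, and $\mathcal V$ is bounded at the edge of the core. So $\mathcal V$ is bounded above in the outer region. Consequently $\mathsf w\gtrsim1$ there, and
$$\int_{\rm outer}\big((Q-2)^2+r^2\big)dx\lesssim1 .$$
At the surface $R=\mathsf w\sqrt A\gtrsim1$. Since $dx=\mathsf w\,dr/r$, we get $L\to\infty$.

By (13), $Q_x$ and $Q_{xx}$ are bounded. Integration by parts gives $\int_{\rm outer}Q_x^2\lesssim L^{1/2}$. Finally use $\mathsf w^2-1=\mathsf wQ_x/Q+Q-2-r^2Q$. ∎

### 3.2 Independence of the frequencies

**Lemma 6.**

(a) *The functions $1,\hat\omega_1,\hat\omega_2,\dots$ of $\rho_c$ are linearly independent on every open interval in $\mathcal S$.*

(b) *There are an integer $j_0$ and linearly independent analytic functions $\Gamma_1,\Gamma_2,\dots$ on $(1,\infty)$ such that*
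$$\frac{L\sqrt{\lambda_j}}\pi\sim j+j_0+\sum_{i\ge1}\Gamma_i(\rho_c)\,(j+j_0)^{1-2i}\qquad(j\to\infty).$$
*The expansion is locally uniform in $\rho_c$, with all derivatives.*

*Proof of (a).* For $f$ compactly supported in $(0,L)$,
$$\mathfrak a[rf]=\int\Big(f_x^2+\Big(\frac{1+\mathsf w_x}{\mathsf w^2}-\mathsf U\Big)f^2\Big)dx .$$
By Lemma 5 the potential tends to $1-4=-3$ in the mean. Test with $f(x/L)$, where $f$ ranges over a $j$-dimensional subspace of $C_c^\infty(\frac12,1)$. The min–max principle gives $\lambda_j<0$ for large $\rho_c$.

Thus $\lambda_j$ takes both signs. Near a boundary point of $\{\lambda_j<0\}$, simplicity provides a parameter with $\lambda_j<0<\lambda_{j+1}$.

Suppose a finite real relation $a_0+\sum_{i\ge j}a_i\hat\omega_i=0$ holds, with $j\ge1$ and $a_j\ne0$. Continue it analytically to that parameter, along a path close to the real axis that avoids the zeros of the $\lambda_i$ involved. There the $j$th term is nonzero and imaginary, while all other terms are real. This is a contradiction.

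*Proof of (b).* For large $\lambda$ put $\mathsf r=r(1+\mathsf U/\lambda)^{-1/2}$ and $G=\mathsf r\,\Xi_x/r^2$. Then (11) becomes
$$G_{xx}+(\lambda+W)G=0,\qquad W=\mathsf U-\mathsf r_{xx}/\mathsf r,$$
$$G(0)=0,\qquad (\lambda+\mathsf U-\mathsf b\,\mathsf r_x/\mathsf r)G+\mathsf bG_x=0\ \text{ at }x=L .$$
Since $r$ is odd and $\mathsf U$ is even in $x$, the potential $W$ is smooth at $x=0$. It is analytic in $1/\lambda$.

Solve the equation $\mathsf k^2=\lambda+W+\mathsf k^{1/2}(\mathsf k^{-1/2})_{xx}$ by a formal series
$$\mathsf k=\lambda^{1/2}+\sum_{i\ge1}\mathsf k_i(x)\lambda^{1/2-i}.$$
Each $\mathsf k_i$ is a universal polynomial in the coefficients of $W$ and their $x$-derivatives. By variation of constants, truncations of $\mathsf k^{-1/2}\sin\int_0^x\mathsf k$ approximate $G$ in $C^1$ to any order in $1/\lambda$. So, to any order, the boundary condition reads
$$L\Big(\lambda^{1/2}+\sum_{i\ge1}\mathsf g_i\lambda^{1/2-i}\Big)\in\pi\mathbb Z,\qquad \mathsf g_i=\frac1L\Big(\int_0^L\mathsf k_i\,dx+\mathsf t_i\Big). \tag{14}$$
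Here $\mathsf t_i$ is a polynomial in $\mathsf b$ and in the boundary values of $\mathsf U$, $r_x/r$ and their derivatives.

Rescale $x$ to a fixed interval. The error estimates are then uniform for $\rho_c$ in a complex neighbourhood of any compact real interval and for $|\operatorname{Im}(L\sqrt\lambda)|\le1$. Rouché's theorem gives one root for each large integer in (14). Inverting the series gives the stated expansion, and Cauchy's estimates give the derivatives. The integer $j_0$ is constant by continuity.

It remains to prove independence. Let $\rho_c\to\infty$. The $\mathsf t_i$ and the contributions of the core are bounded. In the outer region, (13) expresses $\mathsf k_i$ as a fixed smooth function of $(r,\mathsf w,Q)$. At the equilibrium $(0,1,2)$ of (13), we have $W\equiv4-1=3$.

By Lemma 5, the series in parentheses in (14) therefore converges, coefficient by coefficient, to the expansion of $\sqrt{\lambda+3}$. Its inverse series converges to the expansion of $\eta\mapsto\sqrt{\eta^2-3}$. Hence
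$$\Gamma_i\cdot(\pi/L)^{2i}\longrightarrow\binom{1/2}{i}(-3)^i\ne0 .$$
Since $L\to\infty$, the $\Gamma_i$ have different growth rates and are linearly independent. ∎

### 3.3 Proof of Proposition 4

Fix $N$ and a compact interval $I\subset\mathcal S$. Consider the functions
$$f=\ell_0+\sum_{i=1}^e\ell_i\hat\omega_{j_i},\qquad 1\le j_1<\dots<j_e=J,$$
where $e\ge1$, all $\ell_i$ are integers, $\ell_1,\dots,\ell_e\ne0$, and $\sum_{i\ge1}|\ell_i|\le N$. We claim that there is an integer $a$ such that, for all such $f$,
$$\max_{i\le a}|f^{(i)}(\rho_c)|\ge a^{-1}J^{-a}\qquad(\rho_c\in I). \tag{15}$$

Suppose not, and take counterexamples with $a\to\infty$. Pass to a subsequence along which $\rho_c$ converges, $e$ and $\ell_1,\dots,\ell_e$ are fixed, and each $j_i$ is either fixed or divergent. The integer
$$\ell_0'=\ell_0+\sum_{\rm divergent}\ell_i(j_i+j_0)$$
is bounded, so we may take it fixed too.

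By Lemma 6(b), the analytic function $\ell_0'+\sum_{\rm fixed}\ell_i\hat\omega_{j_i}$ vanishes to infinite order at the limit point. By Lemma 6(a), there are no fixed indices and $\ell_0'=0$. With $x_i=1/(j_i+j_0)$, we thus have, in any fixed $C^l(I)$,
$$f=\sum_{h=1}^{2N}p_h\Gamma_h+O(x_1^{4N}),\qquad p_h=\sum_i\ell_ix_i^{2h-1}.$$

The odd polynomial $\mathcal P(x)=x\prod_{i\ge2}(x^2-x_i^2)$ has bounded coefficients. Since $x_1^2-x_i^2\gtrsim x_1^3$ for $i\ge2$,
$$\max_{h\le N}|p_h|\gtrsim\Big|\sum_i\ell_i\mathcal P(x_i)\Big|=|\ell_1\mathcal P(x_1)|\gtrsim x_1^{3N}.$$
By independence, analyticity and compactness, there is $a_0$ such that
$$\max_{i\le a_0}\Big|\sum_{h\le2N}p_h\Gamma_h^{(i)}\Big|\gtrsim\max_h|p_h|\qquad\text{on }I.$$
So eventually $\max_{i\le a_0}|f^{(i)}|\gtrsim x_1^{3N}\gtrsim J^{-3N}$. This contradiction proves (15).

For each order $i\ge1$, the derivatives $f^{(i)}$ are bounded uniformly in $f$. We can therefore divide $I$ into $O(J^a)$ intervals, on each of which one derivative of order at most $a$ has modulus at least $(2a)^{-1}J^{-a}$.

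Let $B>a$ and let $J$ be large. By Rolle's theorem and the elementary sublevel set estimate, the set $\{|f|<J^{-B}\}$ is covered by $O(J^a)$ intervals of length $O(J^{-(B-a)/a})$. Only $|\ell_0|\lesssim J$ matters, so there are $O(J^N)$ relevant functions for each $J$.

The set of parameters lying in infinitely many of these sublevel sets thus has Hausdorff dimension at most $a(N+a+1)/(B-a)$. Its intersection over all $B$ has dimension zero. Add the countably many zeros of the functions $f$, and take the union over $N$ and over countably many $I$ covering $\mathcal S$. This defines $\mathcal E$, and (12) holds outside it. ∎

## 4. Approximate solutions

From now on fix $\rho_c\in\mathcal S\setminus\mathcal E$ and set
$$N=20kd .$$
Implicit constants may depend on $\rho_c,k,d$, but not on $\varepsilon$.

We use sequences $\zeta=(\zeta_j)_{j\in\mathbb Z}$, in which $\zeta_0$ stands for $\nu$, with the norms
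$$\|\zeta\|_{(l)}=\sum_j(1+|j|)^l|\zeta_j| .$$
Put $(\iota\zeta)_j=\zeta_{-j}$, and call $\zeta$ *real* if $\iota\zeta=\bar\zeta$.

A polynomial $\sum f_\alpha\zeta^\alpha$ with smooth functions $f_\alpha(y)$ is *tempered* if each norm $\|f_\alpha\|_j$ is bounded by a constant times a power of $\langle\alpha\rangle$. Equivalently, for each $j$ it is a bounded polynomial map from some $\|\cdot\|_{(l)}$ to $\mathcal H^j$.

**Lemma 7.** *There are a tempered polynomial and a vector field*
$$\Psi(\zeta)=\sum_{1\le|\alpha|\le N}\Psi_\alpha\zeta^\alpha,\qquad Y_j(\zeta)=i\Theta_j(\zeta)\zeta_j,$$
*with the following properties.*

* *$\Psi_\alpha\in\mathcal D$, and $\Psi_{1_j}=e_j$ for $j\ne0$.*
* *$\Psi(\iota\zeta)=\sigma\Psi(\zeta)$, and $\Psi$ is real on real sequences.*
* *$\Theta_j=-\Theta_{-j}$ is a real polynomial in $\zeta_0$ and the products $\zeta_l\zeta_{-l}$, with constant term $\omega_j$. Its coefficients grow at most polynomially in all indices.*
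* *The residual $\Psi'(\zeta)Y(\zeta)-\mathcal X(\Psi(\zeta),\zeta_0)$ vanishes to order $N+1$ at $\zeta=0$.*

*Proof.* We use induction on $|\alpha|$. The coefficient of $\zeta^\alpha$ in the residual vanishes if
$$(i\omega\cdot\alpha-\mathcal A)\Psi_\alpha+i\Theta_{j,\alpha'}e_j=R_\alpha .$$
The second term is present only when $\alpha=\alpha'+1_j$ with $\alpha'\ne0$ paired and $j\ne0$. In that case $j$ is unique, and $\Theta_{j,\alpha'}$ is the coefficient of $\zeta^{\alpha'}$ in $\Theta_j$. The right side is a sum of boundedly many multilinear expressions in earlier coefficients, so it is tempered.

If the second term is present, choose it to cancel the $e_j$-component of $R_\alpha$, and take $\Psi_\alpha$ orthogonal to $e_j$. For every other component $e_l$, the multi-index $\alpha+1_{-l}$ is unpaired. So (12), together with $|\omega_l|\simeq|l|$, bounds $|\omega\cdot\alpha-\omega_l|^{-1}$ by a power of $\langle\alpha\rangle$, uniformly in $l$. This determines $\Psi_\alpha\in\mathcal D$. The elliptic estimate $\|f\|_{j+1}\lesssim\|\mathcal Af\|_j+\|f\|_j$ gives tempered bounds in all norms.

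The antiunitary involution $f\mapsto\sigma\bar f$ fixes every $e_j$ and anticommutes with $\mathcal X$. By induction, it fixes $\Psi_\alpha$ and changes the sign of $R_\alpha$. The components of $R_\alpha$ are therefore imaginary, so $\Theta_{j,\alpha'}$ is real. Complex conjugation and uniqueness give $\Psi_{\iota\alpha}=\overline{\Psi_\alpha}$ and $\Theta_{-j}=-\Theta_j$. ∎

By Lemma 1, the residual is analytic. For each $j$ it is thus $O(\|\zeta\|_{(l)}^{N+1})$ in $\mathcal H^j$ when $l$ is large. The flow of $Y$ on real sequences is $\zeta_j\mapsto e^{it\Theta_j(\zeta)}\zeta_j$.

The next lemma constructs a weight that compensates for the amplification of waves along reflected light rays.

**Lemma 8.** *Evaluate $s$ and $b$ at $(\Psi(\zeta),\zeta_0)$, and let $\partial_Y$ denote differentiation along $Y$. There is a tempered polynomial $h(\zeta,y)$, real on real sequences, such that $h(\zeta,R)=h(\zeta,-R)$ and, for some $l$ and uniformly in $y$,*
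$$\partial_Yh+s\,h_y=2b-(2k-1)\,\partial_Y\log s+O(\|\zeta\|_{(l)}^{N+1}). \tag{16}$$

*Proof.* For $0\le|\alpha|\le N$ we must solve
$$i(\omega\cdot\alpha)h_\alpha+c_*h_\alpha'=f_\alpha,\qquad h_\alpha(R)=h_\alpha(-R),$$
where $f_\alpha$ is determined by earlier coefficients. For unpaired $\alpha$, direct integration gives a unique solution, with the divisor $\sin(\pi\hat\omega\cdot\alpha)$. By (12) it obeys tempered bounds.

For paired $\alpha$ we need $\int_{-R}^Rf_\alpha/c_*\,dy=0$. The involution $(\zeta,y)\mapsto(\iota\zeta,-y)$ fixes $s$ and changes the signs of $b$, $\partial_Y$ and $\partial_y$. Suppose the part of $h$ already constructed is invariant. Then $f_{\iota\alpha}=-\sigma f_\alpha$.

In particular $f_\alpha$ is odd when $\alpha$ is paired, so the condition holds. We take the even solution with $h_\alpha(0)=0$. Uniqueness propagates both invariance and reality. ∎

**Lemma 9.** *For every $l$ there is $k_0$ such that, for data as in the Theorem, there is a real $\zeta$ with*
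$$\zeta_0=\nu,\qquad \|\zeta\|_{(l)}\lesssim\varepsilon,\qquad \|u^0-\Psi(\zeta)\|_l\lesssim\varepsilon^{N+1}.$$

*Proof.* We prove the statement with error $\varepsilon^e$, for all $l$ at once, by induction on $e\le N+1$. For $e=1$, take $\zeta_j=0$ for $j\ne0$.

Suppose the statement holds for some $e\le N$. Given $l$, choose $l'\gg l$, and apply the hypothesis at a still higher regularity. Put $f=u^0-\Psi(\zeta)$.

Let $\mathcal B_i(u,\nu)$ be the value at $R$ of the even part of the $i$th formal time derivative, for $i<l'$. By compatibility, $\mathcal B_i(u^0,\nu)=0$. The image under $\Psi$ of the $Y$-orbit of $\zeta$ lies in $\mathcal D$ and solves (6) up to $O(\varepsilon^{N+1})$. So $\mathcal B_i(\Psi(\zeta),\nu)=O(\varepsilon^{N+1})$. Subtracting gives
$$(\mathcal A^if)_e(R)=O(\varepsilon^{e+1})\qquad(i<l').$$

The common kernel in $\mathcal H^{l'}$ of these finitely many functionals is the domain of $\mathcal A^{l'}$. Hence $f=\sum_{j\ne0}\zeta_j'e_j+O(\varepsilon^{e+1})$ in $\mathcal H^{l'}$, with $\zeta'$ real and $\|\zeta'\|_{(l'-1)}\lesssim\varepsilon^e$. For large $l'$ it follows that $\|u^0-\Psi(\zeta+\zeta')\|_l\lesssim\varepsilon^{e+1}$. ∎

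**The approximate solution.** Let $\tau$ be the constant in (18) below, and put
$$J=\varepsilon^{-1/(\tau+3)},\qquad K=J^{1/2}.$$
Take $\zeta(0)$ from Lemma 9, and discard its modes with $|j|>J$. If $k_0$ is large, this changes $\Psi(\zeta(0))$ by $O(\varepsilon^N)$ in any prescribed $\mathcal H^l$. For $t\in\mathbb R$ solve
$$\dot\zeta_j=\big(i\Theta_j(\zeta)-\varepsilon^N\tanh t\big)\zeta_j\quad(j\ne0),\qquad \zeta_0=\nu.$$
Then $|\zeta_j(t)|=\theta(t)|\zeta_j(0)|$ for $j\neq0$, where $\theta(t)=(\cosh t)^{-\varepsilon^N}$. This very weak damping serves only to make certain integrals over $\mathbb R$ finite.

Set
$$\hat u=\Psi(\zeta(t)),\qquad \mathfrak r=\hat u_t-\mathcal X(\hat u).$$
For any prescribed finite range of $i,l$, a sufficiently large $k_0$ ensures that, for all $t$,
$$\|\partial_t^i\zeta\|_{(l)}+\|\partial_t^i\hat u\|_l\lesssim\varepsilon,\qquad \|\partial_t^i\mathfrak r\|_l+\|u^0-\hat u(0)\|_l\lesssim\varepsilon^N .$$

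The order of choices is as follows. First $N$ determines $\Psi,Y,h$, and these determine $\tau$. Then $\tau$ determines how many derivatives are used below. Finally we choose $k_0$.

## 5. A polynomial bound for the linearised flow

Let $Z_t'=Z'(\hat u(t))$ and $\hat s=s(\hat u)$. Define
$$\mathcal L=(Z_t')^{-1}\big(\partial_t-X'(Z(\hat u))\big)Z_t',\qquad \Omega_t(v,v')=\Omega(Z_t'v,Z_t'v').$$
All forms are extended complex bilinearly. Differentiating (7) gives
$$\mathcal Lv=v_t-\mathcal X'(\hat u)v+(Z_t')^{-1}Z''(\hat u)(v,\mathfrak r).$$
By Lemma 3, with $a=1/\hat s$,
$$a\mathcal L=a\partial_t+D+B(t).$$
Here $a$, $B$ and $\Omega_t$ are bounded on $\mathcal H^0$. They differ from their static values by $O(\varepsilon)$, together with as many time derivatives as we need.

For $\mathcal D$-valued functions $v,v'$, identity (9) and the symmetry of $H''$ give
$$\begin{aligned}\frac d{dt}\Omega_t(v,v')&=\Omega_t(\mathcal Lv,v')+\Omega_t(v,\mathcal Lv'),\\ \Omega_t(v_t,v')&=\Omega_t(\mathcal Lv,v')+\mathcal Q(v,v')+O(\varepsilon\|v\|_0\|v'\|_0).\end{aligned} \tag{17}$$

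For $0<|j|\le J$ put $E_j(t)=\partial_{\zeta_j}\Psi(\zeta(t))\in\mathcal D$. Differentiating the residual in Lemma 7 gives
$$\mathcal LE_j=-\sum_{0<|l|\le J}(\partial_{\zeta_j}Y_l)E_l+\mathfrak r_j .$$
For a sufficiently large $\tau$, with all sums over $0<|j|,|l|\le J$,
$$\begin{gathered}\sum_j\|\partial_t^i(E_j-e_j)\|_0+\sum_j|\Theta_j-\omega_j|+\sum_{j,l}|\zeta_l\partial_{\zeta_j}\Theta_l|\lesssim\varepsilon J^\tau,\\ \sum_j\|\partial_t^i\mathfrak r_j\|_0\lesssim\varepsilon^NJ^\tau.\end{gathered} \tag{18}$$
The exponent $\tau$ does not depend on $i$. Indeed, the maps involved are analytic in one fixed norm $\|\cdot\|_{(l)}$, in which the $j$th coordinate vector has size $(1+|j|)^l$. Time derivatives fall only on $\zeta(t)$.

Write $|\cdot|_e$ for the norm of $H^e(\mathbb R_t;\mathcal H^0)$, and put $\gamma=\varepsilon^d$.

**Proposition 10.** *For real $v\in H^1(\mathbb R;\mathcal H^0)\cap L^2(\mathbb R;\mathcal D)$,*
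$$|v|_{-1/2}\lesssim\varepsilon^{-3d-1}\,|(\mathcal L+\gamma)v|_{1/2}.$$

We use two standard facts about Fourier multipliers in $t$. They hold for Hilbert-space-valued functions [Hö, §18.1]. Let $C(t)$ be a bounded operator with sufficiently many bounded time derivatives, and denote the time frequency by $\eta$.

**(P1)** If $\mathsf p$ is a scalar symbol of order $e$, then $[\mathsf p,C]$ has order $e-1$. Its norms are controlled by finitely many derivatives of $C-C_*$, for any constant operator $C_*$.

**(P2)** Let $\mathsf p_1,\mathsf p_2$ be uniformly bounded symbols of order zero, with $|\eta-\eta'|\gtrsim K+|\eta|+|\eta'|$ on the product of their supports. Then $\mathsf p_1C\mathsf p_2:H^{-2}\to H^2$ has norm $O(K^{-l})$ for any prescribed $l$.

Since $K$ is a fixed power of $1/\varepsilon$, we can make the bound in (P2) equal to $O(\varepsilon^N)$.

*Proof.* Put
$$f=(\mathcal L+\gamma)v,\qquad \mathfrak f=|f|_{1/2}+\varepsilon^N|v|_{-1/2}.$$

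**Step 1: low spatial modes.** Let $\psi_j=\Omega_t(v,E_j)$ for $0<|j|\le J$. By (17),
$$\dot\psi_j+(\gamma+i\Theta_j)\psi_j+i\sum_l(\partial_{\zeta_j}\Theta_l)\zeta_l\psi_l=\Omega_t(f,E_j)+\Omega_t(v,\mathfrak r_j).$$
By Lemma 7, $\partial_{\zeta_j}\Theta_l=\zeta_{-j}\Theta_{l|j}$, where $\Theta_{l|j}$ is even in $j$ and odd in $l$. Multiply $\psi_j$ by $\exp(i\int_0^t\Theta_j)$. The coupling matrix becomes
$$\mathcal N_{jl}(t)=i\theta(t)^2\,\zeta_{-j}(0)\,\Theta_{l|j}(t)\,\zeta_l(0).$$
We have $\mathcal N(t)\mathcal N(t')=0$, because the summand is odd in the intermediate index. Apart from the phases, the forward propagator is therefore
$$e^{-\gamma(t-t')}\Big(1-\int_{t'}^t\mathcal N\Big).$$
By (18), $\|\mathcal N\|\lesssim1$. So the solution operator has norm $O(\gamma^{-2})$ on $L^2(\mathbb R)$.

The vector $(\Omega_t(v,\mathfrak r_j))_j$ has $H^{-1}$ norm $O(J^\tau\mathfrak f)$. Write it as $\varphi+\dot\varphi$ with $\|\varphi\|_{L^2}\lesssim J^\tau\mathfrak f$, and apply the solution operator to the equation for $\psi-\varphi$. Since $|\Theta_j|\lesssim J$,
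$$\|\psi\|_{L^2}\lesssim\gamma^{-2}J^{\tau+1}\mathfrak f. \tag{19}$$

**Step 2: low time frequencies.** Let $S_\Lambda$ be the multiplier obtained by dilating a fixed smooth even cutoff. It equals $1$ for $|\eta|\le\Lambda$ and $0$ for $|\eta|\ge2\Lambda$. We take $\Lambda\simeq K$.

Let $\mathsf P$ be the $\mathcal Q$-orthogonal projection onto the $e_j$ with $|j|\le J$. By (9) and (18),
$$\mathcal Q(v,e_j)=-i\omega_j\psi_j+C_j(t)v .$$
The operator $(C_j)_j$ and its time derivatives have norm $O(\varepsilon J^{\tau+2})=O(K^{-1})$. Thus (19) and (P2) give
$$|\mathsf PS_\Lambda v|_0\lesssim\gamma^{-2}J^{\tau+2}\mathfrak f+K^{-1}|S_{4\Lambda}v|_0 .$$

For the complementary part, the equation $Dv=af-av_t-\gamma av-Bv$ and (P2) give
$$|DS_\Lambda v|_0\lesssim\mathfrak f+K|S_{4\Lambda}v|_0 .$$
For $w\in\mathcal D$ we have $\|(1-\mathsf P)w\|_0\lesssim J^{-1}\|\mathcal Aw\|_0\lesssim J^{-1}\|Dw\|_0$. Since $J=K^2$,
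$$|S_\Lambda v|_0\lesssim\gamma^{-2}J^{\tau+2}\mathfrak f+K^{-1}|S_{4\Lambda}v|_0 .$$
Iterate this a large fixed number of times, and finish with $|S_\Lambda v|_0\lesssim K|v|_{-1/2}$. We obtain
$$|S_{8K}v|_0\lesssim\gamma^{-2}J^{\tau+2}\mathfrak f. \tag{20}$$

**Step 3: high time frequencies.** Let $S_+$ be the part of $1-S_K$ with $\eta>0$. Put $V=S_+v$ and $f_+=(\mathcal L+\gamma)V$. Since $D$ commutes with $S_+$,
$$af_+=S_+(af)+[a,S_+](\partial_t+\gamma)v+[B,S_+]v .$$
Split $v=S_{8K}v+(1-S_{8K})v$ in the commutators. Apply (P2) separately to the positive and negative frequency parts of the second summand. With (20), this gives
$$|f_+|_{1/2}\lesssim\mathfrak f+K^2|S_{8K}v|_0\lesssim\gamma^{-2}J^{\tau+3}\mathfrak f. \tag{21}$$
Integrating the first identity in (17) over $\mathbb R$ gives
$$\gamma\Big|\int\Omega_t(V,\bar V)\,dt\Big|\lesssim|f_+|_{1/2}|V|_{-1/2}. \tag{22}$$

We now show that the left side is coercive. Let $\mathsf p$ be a smooth positive symbol equal to $|\eta|^{1/2}$ for $|\eta|\ge1$, and put $U=\mathsf p^{-1}V$. Then $|U|_0\simeq|V|_{-1/2}$. Also $i\mathsf p^2U=U_t$, because $V$ has only positive frequencies. We have
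$$a(\mathcal L+\gamma)U=\mathsf p^{-1}(af_+)+[a,\mathsf p^{-1}](\partial_t+\gamma)V+[B,\mathsf p^{-1}]V .$$
So (P1) and $\gamma\le\varepsilon$ give $|\mathcal LU|_0\lesssim|f_+|_0+\varepsilon|U|_0$. By (P1) again, and the second identity in (17),
$$\begin{aligned}i\int\Omega_t(V,\bar V)\,dt&=\int\Omega_t(U_t,\bar U)\,dt+O(\varepsilon|U|_0^2)\\&=\int\mathcal Q(U,\bar U)\,dt+O\big(\varepsilon|U|_0^2+|f_+|_0|U|_0\big).\end{aligned}$$
Since $\mathcal Q$ is coercive, (22) implies $|V|_{-1/2}\lesssim\gamma^{-1}|f_+|_{1/2}$.

Finally, $v=S_Kv+V+\bar V$ and $J^{\tau+3}=\varepsilon^{-1}$. By (20) and (21), $|v|_{-1/2}\lesssim\varepsilon^{-3d-1}\mathfrak f$. Since $N>3d+1$, the term $\varepsilon^N|v|_{-1/2}$ in $\mathfrak f$ can be absorbed. ∎

## 6. Proof of the Theorem

By reversibility it suffices to treat $t\ge0$. Put
$$T=\varepsilon^{-d},\qquad \delta=\varepsilon^{N/2},\qquad w=u-\hat u .$$
The initial jets depend analytically on the data, so $|||w(0)|||_k\lesssim\varepsilon^N$.

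Suppose the solution exists on $[0,T_*]$, where $T_*\le T$, and that
$$|||w(t)|||_k\le\delta\qquad(0\le t\le T_*). \tag{23}$$
We will improve this bound. By Lemma 1 and $\delta^2=\varepsilon^N$,
$$|||w_t-\mathcal X'(\hat u)w|||_{k-1}\lesssim\varepsilon^N. \tag{24}$$
In particular $\mathcal Lw=O(\varepsilon^N)$ in $C^1([0,T_*];\mathcal H^0)$.

### 6.1 Lower derivatives

On $[0,\min(1,T_*)]$, the ordinary energy estimate gives $|||w|||_1\lesssim\varepsilon^N$.

Suppose $T_*>1$. Let $\vartheta$ be a smooth cutoff that vanishes near $t=0$ and equals $1$ for $t\ge\frac12$. Extend $\mathcal L(\vartheta w)$ from $[0,T_*]$ to a function $G$ supported in $[0,T_*+1]$, with $|G|_1\lesssim T^{1/2}\varepsilon^N$. Solve $\mathcal LW=G$ with values in $\mathcal D$ and $W=0$ for $t\le0$. By uniqueness, $W=\vartheta w$ on $[0,T_*]$.

For fixed $\varepsilon$, both $W$ and $W_t$ remain bounded as $t\to\infty$. To see this, use the coercive energy $H''(Z(\hat u))(Z_t'W,Z_t'W)$. By (9), where $G=0$ its derivative comes only from the time dependence of $H''(Z(\hat u))$. This contribution is integrable in time because of the damping. The same argument applies to $W_t$, whose equation has the additional integrable coefficients $a_t$ and $B_t$.

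Proposition 10 therefore applies to $e^{-\gamma t}W$ and gives
$$|e^{-\gamma t}W|_{-1/2}\lesssim\ell:=\varepsilon^{N-4d-1}.$$

Let $1\le t\le T_*$, so that $\gamma t\le1$. Average $w$ against a bump of integral one supported in $[t-\lambda,t]$, with $\lambda\le\frac12$. The bump has $H^{1/2}$ norm $O(\lambda^{-1})$. Since $\|w_t\|_0\le\delta$,
$$\|w(t)\|_0\lesssim\lambda\delta+\lambda^{-1}\ell .$$
Choosing $\lambda=(\ell/\delta)^{1/2}$ shows that $\|w\|_0\lesssim(\delta\ell)^{1/2}$ on all of $[0,T_*]$.

Interpolate in space with (23), and use (24) to recover the time derivatives. Since $N=20kd$,
$$|||w|||_{k-1}\lesssim\|w\|_{k-1}+\varepsilon^N\lesssim\delta(\ell/\delta)^{1/(2k)}\le\delta\varepsilon^{4d}. \tag{25}$$

### 6.2 The top derivative

Put
$$v=\partial_t^kw,\qquad v_-=\partial_t^{k-1}w\in\mathcal D,\qquad \mathfrak e=\delta\varepsilon^{2d}.$$
Solve (24) for $Dw$, and use ellipticity of $D$ successively, starting from the highest time derivative. With (25), this gives
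$$|||w|||_k\lesssim\|v\|_0+\mathfrak e,\qquad \|v+\hat sDv_-\|_0\lesssim\mathfrak e. \tag{26}$$
By (8), (23), (25) and (26), we also have $\|\mathcal Kv\|_0\lesssim\mathfrak e$.

Let $s=s(u)$ be the speed of the exact solution, and evaluate $b,\tilde b,\mathcal K$ at $\hat u$. The exact difference equation is
$$w_t+sDw=-(s-\hat s)D\hat u+F(u)-F(\hat u)-\mathfrak r .$$
By Lemmas 1 and 3, its right side equals $-bw-\tilde b\sigma w-\mathcal Kw$, up to a term whose $k$th time derivative is $O(\varepsilon^N)$ in $\mathcal H^0$. Differentiating $k$ times and using (26), we get
$$v_t+sDv+\Big(b-k\frac{\hat s_t}{\hat s}\Big)v+\tilde b\,\sigma v=O(\mathfrak e)\quad\text{in }\mathcal H^0. \tag{27}$$
The function $v$ is a mild solution of this linear equation. The identities below hold for $\mathcal D$-valued solutions, and for $v$ by approximation.

Evaluate the weight $h$ of Lemma 8 at $\zeta(t)$, and set
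$$\mathcal E_1=\langle s^{-1}e^hv,v\rangle\simeq\|v\|_0^2 .$$
Since $h(R)=h(-R)$, multiplication by $e^h$ preserves $\mathcal D$. Skew-adjointness gives $-2\langle e^hv,Dv\rangle=\langle[D,e^h]v,v\rangle$. By (5) and (27),
$$\dot{\mathcal E}_1=\Big\langle\frac{e^h}{\hat s}\Big(h_t+\hat sh_y-2b+(2k-1)\frac{\hat s_t}{\hat s}\Big)v,v\Big\rangle+\langle b_1\sigma v,v\rangle+O(\mathfrak e\delta).$$
Here $b_1$ is the even part of the smooth function $(e^h-\sigma e^h)/y-2e^h\tilde b/\hat s$. By (16), the first term is $O(\varepsilon^N\delta^2)$.

To remove the second term, put
$$f=\frac{b_1}{a+\sigma a},\qquad \mathcal E_2=\langle f\sigma v_-,s^{-1}v\rangle,$$
where $a=1/\hat s$ as before. The function $f$ is even, so $f\sigma v_-\in\mathcal D$. By (25), $\mathcal E_2=O(\mathfrak e\delta)$. Using (27), then (5), and then (26),
$$\begin{aligned}\dot{\mathcal E}_2&=\langle fa\,\sigma v,v\rangle+\langle D(f\sigma v_-),v\rangle+O(\mathfrak e\delta)\\&=\langle fa\,\sigma v,v\rangle-\langle f\sigma Dv_-,v\rangle+O(\mathfrak e\delta)\\&=\langle b_1\sigma v,v\rangle+O(\mathfrak e\delta).\end{aligned}$$
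Thus $\frac d{dt}(\mathcal E_1-\mathcal E_2)=O(\mathfrak e\delta)$. Integrating and using (26),
$$|||w(t)|||_k^2\lesssim T\mathfrak e\delta=\varepsilon^d\delta^2\qquad(0\le t\le T_*).$$
For small $\varepsilon$ this strictly improves (23). By Lemma 2 and continuity, the solution exists on $[0,T]$ and satisfies (23) there.

### 6.3 Conclusion

Statement 1 follows from (23) and $|||\hat u|||_k\lesssim\varepsilon$.

By Lemma 1, $\varrho-1$ and $\mu-\mu_*$ are $O(\varepsilon)$ uniformly. Since $m/r=y^2\mu/\varrho$, this gives the estimates in statement 2, and also $A>0$. The TOV equation gives $\log n_*(y)\gtrsim R-y$ on $[0,R]$. On the other hand $q(R)=0$ and $|q_y|\lesssim\varepsilon$. So $n>1$, and hence $p>0$, in the interior.

Finally, on $[0,T]$ the damping changes the moduli of the $\zeta_j$ by a factor $1+O(\varepsilon^{N-d})$, and their phases by $O(\varepsilon^{N-2d-1})$. So $u$ is within $O(\delta)$, in $\mathcal H^k$, of
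$$\Psi\Big(\big(e^{it\Theta_j(\zeta(0))}\zeta_j(0)\big)_j\Big).$$
This function is quasi-periodic because $\zeta(0)$ has finite support. The same comparison holds on $[-T,0]$ by reversibility. This proves statement 3. ∎
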